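\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dr}{\dim_{\R}}

\title{Incidences between points and flats of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $m$ points and $n$ flats of dimension $k$ in $\R^d$ or $\C^d$, where $1\le k<d$. We show that one can mark a constant number of $(d-k)$-flats through each point, and a constant number of $(k-1)$-flats in each $k$-flat, with the following property. In all but
$$
O\left((mn)^{\eps}\, m^{\frac{k+1}{d+1}}\, n^{\frac{d}{d+1}}\right)
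$$
of the incidences $(p,h)$, either $p$ lies on a marked flat of $h$, or $h$ shares a line with a marked flat of $p$. This expression therefore bounds all the incidences under two local and linear nondegeneracy conditions. The exponents are the best possible for every $k$ and $d$.

For lines these are the exponents of Szemer\'edi and Trotter, of Guth and Katz, and of Sharir and Solomon. For hyperplanes our conditions remove the second term of the Elekes--T\'oth bound. For $2\le k\le d-2$ we know of no earlier bound of this strength. The bound also applies on $d$-dimensional varieties, with no dependence on their degree or on the way they are embedded, beyond the ambient dimension. We also obtain a projection theorem for finite sets in every rank, and the analogous incidence bound for every algebraic family of hypersurfaces with nonzero rotational curvature.

The main new tool is a system of polynomial partitions, one for each finite set, in which partitions of unrelated sets can be overlaid at almost no cost in crossing numbers.
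\end{abstract}

\section{Introduction}

Throughout, $\F$ is $\R$ or $\C$, and a \emph{$k$-flat} is an affine subspace of dimension $k$ over $\F$. Given a set $P$ of $m$ points and a set $H$ of $n$ such flats, we write $I(P,H)$ for the number of pairs $(p,h)\in P\times H$ with $p\in h$. For lines in the plane, Szemer\'edi and Trotter~\cite{SzT} proved the tight bound $O(m^{2/3}n^{2/3}+m+n)$, and T\'oth~\cite{Toth} and Zahl~\cite{Zahl} carried it over to $\C^2$. Guth and Katz discovered that lines which make real use of a third dimension have fewer incidences.

\begin{theorem}[Guth and Katz~\cite{GK}]
If $H$ consists of lines in $\R^3$, at most $s$ in any plane, then
$$
I(P,H)=O\left(m^{1/2}n^{3/4}+m^{2/3}n^{1/3}s^{1/3}+m+n\right).
$$
\end{theorem}

Sharir and Solomon~\cite{SS4} obtained a bound in $\R^4$ whose leading term is essentially $m^{2/5}n^{4/5}$. In~\cite{SS} they treated points on real and complex varieties of dimensions two and three. They closed that paper by asking for bounds on varieties of higher dimension, and for bounds, under appropriate restrictions, with $k$-flats in place of lines.

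Lines are by now well understood. Walsh~\cite{Walsh} reached the leading term $m^{2/(d+1)}n^{d/(d+1)}$ in $\R^d$, with further terms that measure how the lines concentrate on varieties. Sheffer and Zahl~\cite{ShZ} proved a Guth--Katz bound in $\C^3$, and Lewko~\cite{Lewko} recently extended the planar theorem to all fields.

Flats of higher dimension are harder, because many of them can share many points. Walsh's estimates cover only objects whose dimensions differ by one. Solymosi and Tao~\cite{SoTa} assume that two flats share at most one point, and recover the planar exponents. Other results exclude a complete bipartite subgraph~\cite{DoSh,FPSSZ}. When $k\ge 2$, both kinds of assumption rule out the integer grids that supply the natural lower bounds. A condition that admits grids was introduced by Elekes and T\'oth. Call a $k$-flat $h$ \emph{$\beta$-spread} if no $(k-1)$-flat contains more than $\beta|P\cap h|$ points of $P\cap h$.

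\begin{theorem}[Elekes and T\'oth~\cite{ET}]\label{th:ET}
For $d\ge3$ and sufficiently small $\beta=\beta(d)>0$, the number of $\beta$-spread hyperplanes in $\R^d$ that contain at least $t$ of $m$ given points is
$$
O\left(m^d/t^{d+1}+m^{d-1}/t^{d-1}\right).
$$
\end{theorem}

This applies to $k$-flats after a projection to $\R^{k+1}$, but then it gains nothing from the remaining dimensions. That gain is the whole point of the Guth--Katz theorem.

\paragraph{Our results.}
We obtain the full gain, for all $k$ and $d$ and over both fields. We write $O^*(X)$ for a quantity that is at most $A(mn)^\eps X$, where $\eps>0$ is fixed arbitrarily in advance, and $A$ depends only on $\eps$ and on the ambient dimension. That dimension is denoted by $D$, and may exceed $d$. The case $D=d$ is the one to keep in mind. Our main theorem makes no assumption on $P$ and $H$.

\begin{theorem}\label{th:main}
Let $1\le k<d\le D$, let $P$ be a set of $m$ points, and let $H$ be a set of $n$ $k$-flats in $\F^D$. One can mark $O_{\eps,D}(1)$ flats of dimension $d-k$ through each $p\in P$, and $O_{\eps,D}(1)$ flats of dimension $k-1$ in each $h\in H$, so that there are only
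\begin{equation}\label{eq:main}
O^*\left(m^{\frac{k+1}{d+1}}\,n^{\frac{d}{d+1}}\right)
\end{equation}
incidences $(p,h)$ in which $p$ lies on no marked flat of $h$, and $h$ meets every marked flat of $p$ only at $p$.
\end{theorem}

In the plane, the marks remove $O(1)$ incidences from each point and each line, so they account for the terms $m+n$ of Szemer\'edi and Trotter. In general they take over the role of all the lower-order terms.

\paragraph{Spread configurations.}
Call a point $p\in P$ \emph{$(d,\beta)$-spread} if each $(d-k)$-flat through $p$ shares a line with at most a $\beta$-fraction of the flats of $H$ through $p$. For lines, this says that no $(d-1)$-flat contains more than a $\beta$-fraction of the lines through $p$. For hyperplanes in $\F^d$ it is dual to the condition of Elekes and T\'oth. From now on we put $c=d-k$.

\begin{theorem}\label{th:spread}
There is a constant $\beta=\beta(D)>0$ for which the following holds. In the setting of Theorem~\ref{th:main}, assume that all points of $P$ are $(d,\beta)$-spread.

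\smallskip\noindent
{\bf (a) Spread flats:} If all flats of $H$ are $\beta$-spread, then
$$
I(P,H)=O^*\left(m^{\frac{k+1}{d+1}}\,n^{\frac{d}{d+1}}\right).
$$
{\bf (b) Arbitrary flats:} If no $j$-flat lies in more than $s_j$ flats of $H$, for $1\le j\le k$ (with $s_k=1$), then
$$
I(P,H)=O^*\Big(n+\sum_{j=1}^k \left(m^{j+1}n^{c+j}s_j\right)^{\frac1{c+j+1}}\Big).
$$
{\bf (c) Tightness:} For every $\beta>0$ there is a constant $A$ such that, whenever $Am^{c/d}\le n\le m^{k+1}/A$, some configuration of at most $m$ points and at most $n$ flats satisfies the assumptions of (a) and has $\Omega(m^{(k+1)/(d+1)}n^{d/(d+1)})$ incidences. Each term of the sum in (b) is also attained by suitable configurations.
\end{theorem}

Up to constant factors, the range in (c) is the whole range in which $m^{(k+1)/(d+1)}n^{d/(d+1)}$ exceeds $m+n$. Since $\beta$ is arbitrary there, the exponents in Theorem~\ref{th:main} cannot be improved either, whatever constant number of marks is allowed.

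Part (b) gives a counterpart for finite sets, with explicit exponents, of the discretized projection theorems of Bourgain~\cite{Bourgain} and He~\cite{He}.

\begin{corollary}\label{cor:proj}
Let $P$ be a set of $m$ points in $\F^d$, and $\Theta$ a set of $r$ linear subspaces of dimension $k$. Assume that no $c$-dimensional subspace meets more than $\beta(d)r$ of them nontrivially, and that no $j$-dimensional subspace lies in more than $s_j$ of them, where $s_0=r$ and $s_k=1$. Then, for some $\theta\in\Theta$, the image of $P$ in $\F^d/\theta$ has size
$$
\Omega_{\eps,d}\Big((mr)^{-\eps}\min_{0\le j\le k}\left(m^c r/s_j\right)^{\frac1{c+j}}\Big).
$$
\end{corollary}

\paragraph{Curved hypersurfaces.}
The method is not confined to flats. For a polynomial $\Phi(x,y)$ on $\F^d\times\F^d$, the \emph{rotational curvature} is the determinant
$$
\det\begin{pmatrix}0&(\nabla_y\Phi)^T\\ \nabla_x\Phi&\left(\partial_{x_i}\partial_{y_j}\Phi\right)_{i,j}\end{pmatrix}.
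$$

\begin{theorem}\label{th:curved}
Let $d\ge2$, let $P,Q\subset\F^d$ have sizes $m,n$, and let $G\subseteq P\times Q$ be a set of pairs at which $\Phi$ vanishes and its rotational curvature does not. Assume that, for each $x\in P$, no proper linear subspace contains $\nabla_x\Phi(x,y)$ for more than a $\beta(d)$-fraction of the neighbors $y$ of $x$. Assume the same for each $y\in Q$ and the vectors $\nabla_y\Phi(x,y)$. Then
$$
|G|=O^*\left((mn)^{\frac d{d+1}}\right),
$$
where the constant also depends on the degree of $\Phi$.
\end{theorem}

For instance, take $\Phi=|x-y|^2-1$. A unit distance graph on $n$ points of $\R^d$ then has $O^*(n^{2d/(d+1)})$ edges, provided that no hyperplane through a vertex contains more than a $\beta(d)$-fraction of its neighbors. This exponent was known for graphs with no large complete bipartite subgraph~\cite{FPSSZ,FK}. Here such subgraphs are allowed.

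\medskip\noindent
{\bf Remarks. (1)} If the points and flats lie on a $d$-dimensional variety $V$, then at a nonsingular point $p$ it suffices to test the $c$-flats inside the tangent flat of $V$. The degree of $V$ plays no role. Theorem~\ref{th:spread} thus answers the question in~\cite{SS} about $k$-flats, under restrictions for which the answer is sharp.

\medskip\noindent
{\bf (2)} Only flats appear in the hypotheses. The quadrics that need separate treatment in~\cite{SS4,SS} are detected by their tangent flats, and no theory of ruled varieties is used.

\medskip\noindent
{\bf (3)} If in part (a) every flat contains at least $t$ points, then $n=O^*(m^{k+1}/t^{d+1})$. Bounds of this shape are familiar for well-distributed point sets~\cite{SoTo,SoVu}. For hyperplanes this is the first term of Theorem~\ref{th:ET} alone, an improvement by a power of $n$ when $m=n$ and $d\ge4$.

\medskip\noindent
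{\bf (4)} If instead every point lies on at least $r$ flats, then $m=O^*(n^{d/c}/r^{(d+1)/c})$. The joints theorems~\cite{TYZ,Zhang}, where they apply, give $(n/r)^{d/c}$. The extra power of $r$ is what distance problems require. For $(e-1)$-flats in $\R^{2e-1}$, the setting of the reduction of Bardwell-Evans and Sheffer~\cite{BES}, our bound reads $n^{(2e-1)/e}/r^2$. Their flats need not be spread, and we claim nothing about distinct distances, for which see~\cite{OAI,TYZa}.

\medskip\noindent
{\bf (5)} The exponents in (\ref{eq:main}) are those of the $L^{(d+1)/(k+1)}\to L^{d+1}$ estimate for the $k$-plane transform, due to Christ~\cite{Christ} and Drury~\cite{Drury}. Rotational curvature is likewise a notion from the theory of Radon transforms. Schlag~\cite{Schlag} discusses this analogy. We use no analytic result.

\paragraph{Overview of the proof.}
One would like to partition $P$ until each flat has about $k+1$ points in each cell that it enters, and then use the fact that these points determine the flat. This fails when the points on a flat resemble a grid with unequal sides. Inside the cells they then span $k$ dimensions only at first, later $k-1$ dimensions, and so on, and no single stopping time gives the right bound.

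We use all $k$ stopping times together. At each of them, and for each cell, we partition the set of flats that enter the cell. The flats through a point are then subject to $k$ unrelated partitions, and each partition controls one of the $k$ vectors that span such a flat. Theorem~\ref{th:part} allows us to overlay these partitions, and this combines the $k$ estimates into the sharp one.

Section~\ref{sec:pre} develops the tools. Section~\ref{sec:main} proves Theorem~\ref{th:main}, in a form general enough to yield the other upper bounds, which are derived in Section~\ref{sec:rest} together with the lower bounds. Section~\ref{sec:disc} lists some open problems.

\section{Algebraic preliminaries and compatible partitions}\label{sec:pre}

\paragraph{Varieties.}
A \emph{variety} is a Zariski closed subset of $\C^\nu$, and its degree is the sum of the degrees of its irreducible components. It is \emph{real} if it is invariant under conjugation. At a nonsingular real point $p$ of a real irreducible variety $Y$, the tangent space is the complexification of a subspace $T_pY\subseteq\R^\nu$ of dimension $\dim Y$. We use the standard facts that intersections and singular loci of varieties of bounded degree have bounded degree; see~\cite[Section 4]{SoTa}.

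\begin{lemma}\label{le:strat}
The real points of a variety of dimension at most $e$ and degree at most $\Delta$ can be split into $O_{\nu,\Delta}(1)$ sets, each consisting of nonsingular points of a real irreducible variety of dimension at most $e$ and degree $O_{\nu,\Delta}(1)$.
\end{lemma}

\begin{proof}
Assign each point to one irreducible component $Y$ that contains it. If $Y$ is not real, its real points lie on $Y\cap\overline Y$, which has smaller dimension. If $Y$ is real, keep its nonsingular points as one set. The others lie on its singular locus, again of smaller dimension. Induction on $e$ completes the proof.
\end{proof}

\paragraph{Polynomial partitioning.}
We need two known results. The first is usually stated for sets, but its proof by repeated bisection applies equally to multisets. Sizes of multisets are counted with multiplicity.

\begin{theorem}[Guth and Katz~{\cite[Theorem 4.1]{GK}}]\label{th:GKpart}
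For a finite multiset $X$ in $\R^e$ and $K\ge1$, there is a nonzero polynomial $f$ of degree at most $K$ such that each connected component of $\{f\ne0\}$ contains $O_e(K^{-e}|X|)$ points of $X$.
\end{theorem}

\begin{theorem}[Barone and Basu~\cite{BB}; Solymosi and Tao~{\cite[Theorem A.2]{SoTa}}]\label{th:cross}
Let $f$ be a real polynomial on $\R^\nu$ of degree at most $K$, where $K\ge1$. The real points of a variety of dimension at most $a$ and degree at most $\Delta$ meet $O_{\nu,\Delta}(K^a)$ connected components of $\{f\ne0\}$.
\end{theorem}

\paragraph{Compatible partitions.}
A \emph{hierarchy} of depth $J$ on a finite multiset $X$ in $\R^\nu$ is a sequence of $J+1$ partitions of $X$ into nonempty \emph{cells}, of \emph{levels} $0,\dots,J$. The only cell of level $0$ is $X$, each partition refines the preceding one, and copies of a point are never separated. Each cell $\sigma$ carries a real irreducible variety $Y_\sigma$, and all points of $\sigma$ are nonsingular points of $Y_\sigma$. The cells of the next level inside $\sigma$ are its \emph{children}.

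If $W\subseteq\R^\nu$ is given by real polynomial equations, we write $T_pW$ for the common kernel of the differentials of these equations at $p$.

\begin{theorem}\label{th:part}
For all positive integers $\nu,J,\Delta$ there is a constant $C$ with the following property. Given $N\ge2$, one can choose a hierarchy of depth $J$ on every nonempty finite multiset in $\R^\nu$ so that:

\smallskip\noindent
{\bf (a)} If $\sigma'$ is a child of $\sigma$, then either $\dim Y_{\sigma'}<\dim Y_\sigma$, or
$$
Y_{\sigma'}=Y_\sigma\quad\text{and}\quad|\sigma'|\le N^{-\dim Y_\sigma}|\sigma|.
$$
{\bf (b)} Let $\sigma_1,\dots,\sigma_q$, with $q\le J+1$, be cells of a common level $j<J$ in the hierarchies of any $q$ multisets. Let $W\subseteq\R^\nu$ be given by equations of degree at most $\Delta$, and let $a\in\{0,\dots,\nu\}$. Then the points $p\in W\cap\sigma_1\cap\dots\cap\sigma_q$ with
$$
\dr\left(T_pW\cap T_pY_{\sigma_1}\cap\dots\cap T_pY_{\sigma_q}\right)\le a
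$$
determine at most $CN^{a+1/J}$ distinct tuples $(\sigma'_1,\dots,\sigma'_q)$, where $\sigma'_i$ is the child of $\sigma_i$ that contains $p$.
\end{theorem}

Iterating partitions of constant degree, and partitioning a variety through a projection, are well-known devices~\cite{AMS,MP,SoTa}. The feature that we need is that the exponent in (b) does not grow with $q$. We achieve it by running all the constructions on one schedule, fixed in advance.

\begin{proof}
Let $C_1\ge1$ bound the constant in Theorem~\ref{th:GKpart} for all $e\le\nu$. We define constants $\Delta_0=1,R_0,\Delta_1,R_1,\dots$, in this order. They depend only on $\nu,J,\Delta$, and all varieties of level $j$ will have degree at most $\Delta_j$. The variety of level $0$ is $\C^\nu$.

\smallskip\noindent\emph{Construction.}
Suppose that level $j$ has been built. Let $R=R_j\ge2$ be a large constant, specified below, and put $K=C_1R$ and $\ell=\lceil\log_RN\rceil$. Consider a cell $\sigma$ of level $j$, and put $Y=Y_\sigma$ and $e=\dim Y$. If $e=0$, then $\sigma$ is its own only child, with the same variety. Otherwise choose $e$ coordinates that are algebraically independent on $Y$. We perform $\ell$ rounds, starting with $\sigma$ as the only \emph{active} piece.

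In a round, apply Theorem~\ref{th:GKpart} to the projection of each active piece onto the chosen coordinates. This gives a polynomial $f$ of degree at most $K$, which we regard as a polynomial on $\R^\nu$. It does not vanish identically on $Y$. The points of the piece in each component of $\{f\ne0\}$ form a new active piece, smaller by a factor of at least $K^e/C_1\ge R^e$. The points of the piece at which $f=0$ form a single \emph{frozen} piece, which is left alone in the remaining rounds.

After round $\ell$, the active pieces become children of $\sigma$, with variety $Y$. Their sizes are at most $R^{-e\ell}|\sigma|\le N^{-e}|\sigma|$. Each frozen piece lies on a variety of dimension less than $e$ and degree at most $K\Delta_j$. We split it by Lemma~\ref{le:strat} into at most $C_3$ children, where $C_3$ depends only on $\nu,K,\Delta_j$. We let $\Delta_{j+1}\ge\Delta_j$ bound the degrees that the lemma can produce. This proves (a).

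\smallskip\noindent\emph{Counting tuples.}
Intersect the complex zero set of the equations of $W$ with $Y_{\sigma_1},\dots,Y_{\sigma_q}$, and let $W'$ be the union of the components of this intersection that have dimension at most $a$. The dimension of a variety at a point is at most that of its Zariski tangent space. Hence every point $p$ considered in (b) lies on $W'$. The degree of $W'$ is bounded in terms of $\nu,J,\Delta,\Delta_j$, independently of $R$.

Follow the $q$ constructions together, round by round. Fix a tuple of pieces at the start of a round, one from each construction. If the $i$th piece is active, let $f_i$ be its polynomial. (A cell with $e=0$ counts as frozen.) For a point $p$ in all these pieces, let $S$ be the set of active indices with $f_i(p)\ne0$. The next tuple of $p$ is determined by $S$ and by the component of $\{\prod_{i\in S}f_i\ne0\}$ that contains $p$. This product has degree at most $qK$. By Theorem~\ref{th:cross}, applied to $W'$ for each of the at most $2^q$ sets $S$, the tuple has at most $C_2R^a$ successors, where $C_2$ does not depend on $R$.

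We choose $R\ge C_2^J$. After $\ell$ rounds there are at most
$$
R^{\ell(a+1/J)}\le(RN)^{a+1/J}\le R^{\nu+1}N^{a+1/J}
$$
tuples. Splitting the frozen pieces multiplies this by at most $C_3^q$, which proves (b).
\end{proof}

Along a nested chain of cells, the variety changes at most $\nu$ times. Suppose that $|X|\le N^L$ and $J=L+\nu$. Then every cell of level $J$ consists of copies of a single point. Indeed, if its variety had positive dimension, then at least $L+1$ steps of its chain would divide the size by at least $N$, which is impossible.

\paragraph{Counting with labels.}
Our bookkeeping is a pointwise form of entropy, in the spirit of Hrushovski's coarse dimension~\cite{Hr}. Let $G$ be a finite set. A \emph{label} is any function on $G$, and its \emph{classes} are its fibers. For labels $u,w$ we define real functions on $G$ by
$$
\iota(u)(z)=\log_N\frac{|G|}{|\{z'\in G: u(z')=u(z)\}|},\qquad
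\iota(u\mid w)=\iota(u,w)-\iota(w).
$$
Here $(u,w)$ is regarded as a single label. Both functions are nonnegative. If each label in a sequence $u_0,u_1,\dots$ determines the preceding one, and $w$ determines $u_0$, then a telescoping sum gives
\begin{equation}\label{eq:chain}
\iota(u_j\mid w)=\sum_{i<j}\iota(u_{i+1}\mid u_i,w).
\end{equation}

\begin{lemma}\label{le:info}
Let $b:G\to\{0,\dots,\nu\}$. Suppose that, in each class of $w$ and for each $a$, the label $u$ takes at most $N^{a+2/J}$ values on the elements with $b=a$. Then $\iota(u\mid w)\le b+3/J$ on all but $(\nu+1)N^{-1/J}|G|$ elements of $G$.
\end{lemma}

\begin{proof}
Fix $a$ and a class of $w$, of size $M$. A violating element of this class with $b=a$ lies in a class of $(u,w)$ of size less than $N^{-a-3/J}M$. At most $N^{a+2/J}$ such classes occur, so there are at most $N^{-1/J}M$ such elements. Now sum over $a$ and over the classes of $w$.
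\end{proof}

\paragraph{Real and complex subspaces.}
When $\F=\C$ we partition the underlying real space, so the tangent spaces that arise are only real subspaces. The next lemma is the one place where this matters. For a real subspace $T\subseteq\F^D$, let $T^-$ be the largest $\F$-subspace contained in $T$, and let $T^+$ be the $\F$-span of $T$. Fix $1\le c\le D$. For each sign, choose an $\F$-subspace $\Pi^\pm(T)$ of dimension $c$ that either contains $T^\pm$ or is contained in it.

\begin{lemma}\label{le:lin}
Let $E'\subseteq E\subseteq\F^D$ be $\F$-subspaces with $E\cap\Pi^-(T)=E\cap\Pi^+(T)=0$. Put $a=\dim_\F E'$ and $\rho=\dr T-\dr(T\cap E)$. Then
$$
c\,\dr(T\cap E')\le a\rho .
$$
\end{lemma}

\begin{proof}
The number $\rho$ is the real dimension of the image of $T$ in $\F^D/E$. If $T^\pm\cap E\ne0$, then $T^\pm$ is not contained in $\Pi^\pm(T)$. It therefore contains $\Pi^\pm(T)$, and its image in $\F^D/E$ has dimension at least $c$ over $\F$.

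We may assume that $T\cap E'\ne0$. Then $T^+\cap E\ne0$, so the image of $T$ spans at least $c$ dimensions over $\F$, and $\rho\ge c$. This suffices if $\dr(T\cap E')\le a$, which always holds when $\F=\R$. Otherwise $\F=\C$, and the real subspaces $T\cap E'$ and $i(T\cap E')$ of $E'$ have a nonzero intersection. Then $T^-\cap E\ne0$, so $\rho\ge2c$, whereas $\dr(T\cap E')\le2a$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

\paragraph{A common setting.}
We treat flats and curved hypersurfaces together. Let $1\le k<D$. Let $x$ range over $\F^D$, and let $y$ range over the $(D-k)\times(k+1)$ matrices over $\F$. Let $\Phi(x,y)\in\F^{D-k}$ and $\psi(x,y)\in\F^{k+1}$ be polynomial maps. We call $(x,y)$ a \emph{regular incidence} if $\Phi(x,y)=0$ and the following conditions hold at $(x,y)$:
\begin{itemize}
\item[(R1)] The kernel $E$ of $\partial_x\Phi$ has dimension $k$.
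\item[(R2)] $\partial_y\Phi(\varphi)=\varphi\psi$ for every $(D-k)\times(k+1)$ matrix $\varphi$.
\item[(R3)] The map $(\lambda,\xi)\mapsto\lambda\psi+\partial_x\psi(\xi)$ is an isomorphism from $\F\times E$ to $\F^{k+1}$.
\end{itemize}

For flats, write $x=(x',x'')\in\F^k\times\F^{D-k}$, and take
\begin{equation}\label{eq:flat}
\psi=\binom{1}{x'},\qquad \Phi=y\psi-x''.
\end{equation}
After a generic change of coordinates, each of finitely many given $k$-flats has the form $\{x:\Phi(x,y)=0\}$ for a unique $y$. All incidences are then regular, and $E$ is the direction space of the flat.

Fix $1\le c\le D-k$ and put $d=k+c$. A \emph{$B$-marking} assigns to each point $x$ at most $B$ subspaces $\Pi\subset\F^D$ of dimension $c$, and to each matrix $y$ at most $B$ proper subspaces $\Lambda\subset\F^{k+1}$. A regular incidence $(x,y)$ is \emph{marked} if $E\cap\Pi\ne0$ for a subspace $\Pi$ of $x$, or if $\psi\in\Lambda$ for a subspace $\Lambda$ of $y$.

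In the case (\ref{eq:flat}), the first condition says that the flat shares a line with $x+\Pi$. The second confines $x$ to a flat of dimension at most $k-1$ inside the given flat, which we may enlarge to dimension $k-1$.

\begin{proposition}\label{pr:key}
There is a constant $B=B(D)$, and for each $\eps>0$ there are constants $A,\delta>0$, depending only on $\eps$, $D$ and the degrees of $\Phi,\psi$, with the following property. Let $P$ be a set of $m$ points, and let $H$ be a multiset of $n$ matrices, none repeated more than $s$ times. Let $G\subseteq P\times H$ be any set of regular incidences, where different copies of a matrix are distinguished. Then either
\begin{equation}\label{eq:key}
|G|\le A(mn)^\eps\left(m^{k+1}n^ds\right)^{\frac1{d+1}},
\end{equation}
or some $B$-marking leaves at most $\frac12(mn)^{-\delta}|G|$ elements of $G$ unmarked.
\end{proposition}

Theorem~\ref{th:main} follows at once. Apply the proposition, with (\ref{eq:flat}) and $s=1$, to the set of all incidences, then to the unmarked ones, and so on. Since there are at most $mn$ incidences, after at most $\lceil1/\delta\rceil$ steps the remaining set is empty or satisfies (\ref{eq:key}). Each point and each flat has then received at most $B\lceil1/\delta\rceil$ marks. The rest of this section proves the proposition.

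\paragraph{Parameters.}
Regard the spaces of points and of matrices as real spaces, and let $\nu$ be the larger of their dimensions. When $\F=\C$, equations are split into their real and imaginary parts. Let $L$ be a large integer, to be chosen in terms of $\eps$ and $D$, and put
$$
N=(mn)^{1/L},\qquad J=L+\nu .
$$
Let $\Delta$ bound the degrees of $\Phi$ and $\psi$. We use Theorem~\ref{th:part} in both spaces, with these values of $N,J,\Delta$. We may assume that $G$ is nonempty, and that $N$ exceeds any given constant depending on $\nu,J,\Delta$, since otherwise $|G|\le mn\le A$ for a suitable $A$.

Below, $O(1)$ denotes a quantity bounded in terms of $D$ alone, and in particular \emph{independent of $L$}. We regard the point $x$ and the matrix $y$ of an element $z\in G$ as labels on $G$. The label $y$ does not distinguish between copies of a matrix.

\paragraph{The hierarchies.}
Take the hierarchy of the multiset $\{x(z):z\in G\}$. For $0\le j\le J$, let $u_j$ be the cell of level $j$ that contains $x$. Let $T_j$ be the tangent space at $x$ to the variety of this cell, and put
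$$
\rho_j=\dr T_j-\dr(T_j\cap E).
$$
Next, for each $j$ and each cell $\sigma$ of level $j$, take the hierarchy of the multiset $\{y(z):u_j(z)=\sigma\}$. For $0\le i\le J$, let the label $v_{j,i}$ record $u_j$, together with the cell of level $i$ that contains $y$ in the hierarchy belonging to $u_j$. Let $U_{j,i}$ be the tangent space at $y$ to the variety of that cell. It is a real space of matrices, determined by $u_j$ and $y$. Put
$$
F=\{\varphi:\varphi\psi=0\},\qquad
r_{j,i}=\dr(U_{j,i}\psi)=\dr U_{j,i}-\dr(U_{j,i}\cap F).
$$
All these objects are functions of $z\in G$. Since $|G|\le N^L$, the label $u_J$ determines $x$, and each $v_{j,J}$ determines $y$.

Call two elements of $G$ \emph{$j$-equivalent} if they have the same $y$, the same $u_j$, and the same numbers $r_{j',i}$ for all $j'\le j$ and all $i$. Let $\Lambda_j(z)\subseteq\F^{k+1}$ be the $\F$-span of the vectors $\psi(z')$, over all $z'$ that are $j$-equivalent to $z$, and put
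$$
a_j=\dim_\F\Lambda_j-1,\qquad E_j=\{\xi\in E:\partial_x\psi(\xi)\in\Lambda_j\}.
$$
The equivalence classes shrink as $j$ grows, so
$$
k\ge a_0\ge a_1\ge\dots\ge a_J=0.
$$
Since $\psi\in\Lambda_j$, condition (R3) gives $\dim_\F E_j=a_j$. For flats, $a_j$ is simply the dimension of the affine hull of the points in the class.

\paragraph{The marking.}
To each point $x$ we assign the subspaces $\Pi^\pm(T_j)$ of Lemma~\ref{le:lin}, for all $j$. The spaces $T_j$ depend only on $x$ and take at most $\nu+1$ distinct values, so $x$ receives at most $2(\nu+1)$ subspaces.

To each matrix $y$ we assign those spaces $\Lambda_0(z)$, with $y(z)=y$, that are proper. The label $u_0$ is constant, so the spaces $U_{0,i}$ depend only on $y$, and they take at most $\nu+1$ distinct values. Hence the elements with a given $y$ form at most $(\nu+1)^{\nu+1}$ classes under $0$-equivalence.

We thus have a $B$-marking with $B=2(\nu+1)^{\nu+1}$. Every unmarked element satisfies
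\begin{equation}\label{eq:unm}
a_0=k\qquad\text{and}\qquad c\,\dr(T_j\cap E_j)\le a_j\rho_j\quad\text{for all }j.
\end{equation}
The equality holds because $\psi\in\Lambda_0$, and the inequality is Lemma~\ref{le:lin}.

\paragraph{Typical incidences.}
Write $v_i=(v_{0,i},v_{1,i},\dots,v_{J,i})$. This label overlays $J+1$ hierarchies. Let $\mu(y)\le s$ be the multiplicity of $y$ in $H$. Call $z\in G$ \emph{typical} if the following inequalities hold at $z$, for all indices for which they are defined:
\begin{align}
\iota(u_{j+1}\mid u_j,y)&\le\dr(T_j\cap E_j)+3/J,\label{eq:t1}\\
\iota(v_{j,i+1}\mid v_{j,i},x)&\le\dr(U_{j,i}\cap F)+3/J,\label{eq:t2}\\
\iota(v_{i+1}\mid v_i,x)&\le\dr(U_{0,i}\cap\dots\cap U_{J,i}\cap F)+3/J,\label{eq:t3}\\
\iota(x)\le\log_Nm+1,&\qquad\iota(y)\le\log_N\big(n/\mu(y)\big)+1.\label{eq:t4}
\end{align}

\begin{lemma}\label{le:typ}
All but at most $\frac12N^{-1/(2J)}|G|$ elements of $G$ are typical.
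\end{lemma}

\begin{proof}
For (\ref{eq:t1}), fix $u_j$ and $y$. The corresponding elements form a number of $j$-equivalence classes that is bounded in terms of $\nu$ and $J$. The points of one class lie on
$$
W=\{x:\Phi(x,y)=0,\ \psi(x,y)\in\Lambda_j\}.
$$
This set is given by equations of degree at most $\Delta$, and $T_xW=E_j$. Apply Theorem~\ref{th:part}(b), with $q=1$, to each class. Since $N$ is large, $u_{j+1}$ takes at most $N^{a+2/J}$ values on the elements with $\dr(T_j\cap E_j)=a$. Thus Lemma~\ref{le:info} applies.

For (\ref{eq:t3}), fix $x$ and $v_i$. This fixes $J+1$ hierarchies in the space of matrices, and one cell of level $i$ in each. The relevant matrices lie in all these cells, and on $W=\{y:\Phi(x,y)=0\}$. By (R2) we have $T_yW=F$. Theorem~\ref{th:part}(b), now with $q=J+1$, again verifies the assumption of Lemma~\ref{le:info}. For (\ref{eq:t2}), fix $x$ and $v_{j,i}$, and use the same $W$ with $q=1$.

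An element that violates (\ref{eq:t4}) lies in a class of $x$ of size less than $|G|/(mN)$, or in a class of $y$ of size less than $\mu(y)|G|/(nN)$. There are at most $2|G|/N$ such elements.

Altogether, the fraction of elements that are not typical is at most $N^{-1/J}$ times a constant depending on $\nu$ and $J$. The lemma follows because $N$ is large.
\end{proof}

Put $\delta=1/(2JL)$. If every typical element is marked, Lemma~\ref{le:typ} gives the second alternative of the proposition. We may therefore fix one element $z$ that is both typical and unmarked. All quantities are evaluated at $z$ from now on. We will bound from below the number
$$
M=\iota(x)+\iota(y)-\iota(x,y).
$$

\paragraph{Stopping at one level.}
Each level of the hierarchy of the points gives one such bound.

\begin{lemma}\label{le:one}
For every $0\le j\le J$,
$$
M\ge\sum_{j'<j}\rho_{j'}+\sum_{i<J}r_{j,i}-O(1).
$$
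\end{lemma}

\begin{proof}
Expanding the definitions gives
$$
M=\big[\iota(u_j)-\iota(u_j\mid y)\big]+\big[\iota(y\mid u_j)-\iota(y\mid x)\big].
$$
By Theorem~\ref{th:part}(a), we have $\iota(u_{j'+1}\mid u_{j'})\ge\dr T_{j'}$ for all but at most $\nu$ values of $j'$. Together with (\ref{eq:chain}), (\ref{eq:t1}) and $E_{j'}\subseteq E$, this gives
$$
\iota(u_j)\ge\sum_{j'<j}\dr T_{j'}-\nu^2,\qquad
\iota(u_j\mid y)\le\sum_{j'<j}\dr(T_{j'}\cap E)+3 .
$$
So the first bracket is at least $\sum_{j'<j}\rho_{j'}-O(1)$.

For the second bracket, apply (\ref{eq:chain}) to $v_{j,0},\dots,v_{j,J}$, first with $w=u_j$ and then with $w=x$. Both of these labels determine $v_{j,0}$, and $v_{j,J}$ has the same classes as $(u_j,y)$. Theorem~\ref{th:part}(a) and (\ref{eq:t2}) yield
$$
\iota(y\mid u_j)\ge\sum_{i<J}\dr U_{j,i}-\nu^2,\qquad
\iota(y\mid x)\le\sum_{i<J}\dr(U_{j,i}\cap F)+3 .
$$
So the second bracket is at least $\sum_{i<J}r_{j,i}-O(1)$.
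\end{proof}

\paragraph{Combining $k$ levels.}
For $1\le a\le k$, let $j(a)$ be the largest $j$ with $a_j\ge a$. It exists because $a_0=k$, and it is less than $J$ because $a_J=0$. By monotonicity, $a_j\ge a$ if and only if $j\le j(a)$.

\begin{lemma}\label{le:two}
We have
\begin{align}
c\,\iota(x\mid y)&\le\sum_{a=1}^k\ \sum_{j<j(a)}\rho_j+O(1),\label{eq:x}\\
\iota(y\mid x)&\le\sum_{a=1}^k\ \sum_{i<J}r_{j(a),i}+O(1).\label{eq:y}
\end{align}
\end{lemma}

\begin{proof}
By (\ref{eq:chain}), (\ref{eq:t1}) and (\ref{eq:unm}),
$$
c\,\iota(x\mid y)\le c\sum_{j<J}\dr(T_j\cap E_j)+3c
\le\sum_{j<J}a_j\rho_j+3c=\sum_{a=1}^k\ \sum_{j\le j(a)}\rho_j+3c .
$$
Dropping the terms with $j=j(a)$ costs at most $k\nu$, and gives (\ref{eq:x}).

For (\ref{eq:y}), we construct a basis $\psi_0,\dots,\psi_k$ of $\F^{k+1}$, starting with $\psi_0=\psi(z)$. Suppose that $\psi_0,\dots,\psi_{a-1}$ have been chosen. The space $\Lambda_{j(a)}$ has dimension at least $a+1$. Hence there is an element $z_a$, which is $j(a)$-equivalent to $z$, such that $\psi_a=\psi(z_a)$ lies outside their span. The elements $z_a$ and $z$ have the same $y$ and the same $u_{j(a)}$, so they have the same spaces $U_{j(a),i}$. They also have the same ranks $r_{j(a),i}$. Therefore
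$$
\dr\left(U_{j(a),i}\,\psi_a\right)=r_{j(a),i}\qquad\text{for all }i .
$$
A matrix $\varphi\in F$ annihilates $\psi_0$, so it is determined by $\varphi\psi_1,\dots,\varphi\psi_k$. If it also lies in all of $U_{0,i},\dots,U_{J,i}$, then $\varphi\psi_a\in U_{j(a),i}\,\psi_a$ for each $a$. It follows that
$$
\dr(U_{0,i}\cap\dots\cap U_{J,i}\cap F)\le\sum_{a=1}^kr_{j(a),i}.
$$
Since $x$ determines $v_0$, and $(v_J,x)$ has the same classes as $(x,y)$, summing (\ref{eq:t3}) over $i<J$ gives (\ref{eq:y}).
\end{proof}

\paragraph{Completing the proof.}
Add the inequalities of Lemma~\ref{le:one} for $j=j(1),\dots,j(k)$, and apply Lemma~\ref{le:two}. We obtain
$$
kM\ge c\,\iota(x\mid y)+\iota(y\mid x)-O(1).
$$
Since $d=k+c$, this rearranges to
$$
(d+1)\,\iota(x,y)\le(k+1)\,\iota(x)+d\,\iota(y)+O(1).
$$
At most $\mu(y)$ elements of $G$ share the pair $(x,y)$, so $\iota(x,y)\ge\log_N(|G|/\mu(y))$. With (\ref{eq:t4}) we conclude that
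$$
|G|^{d+1}\le N^{O(1)}m^{k+1}n^d\mu(y)\le(mn)^{O(1)/L}\,m^{k+1}n^ds .
$$
The constant in $O(1)$ does not depend on $L$, so (\ref{eq:key}) holds once $L$ is large enough in terms of $\eps$ and $D$. This proves Proposition~\ref{pr:key}, and with it Theorem~\ref{th:main}. \qed

\section{Proofs of Theorems~\ref{th:spread} and~\ref{th:curved}}\label{sec:rest}

Let $B=B(D)$ be valid in Proposition~\ref{pr:key} for all $k<D$, and put $\beta(D)=4^{-D}/B$. Write $I=I(P,H)$, and assume that $I>0$.

\paragraph{Spread flats.}
Apply the proposition to the set of all incidences, with $s=1$. In part (a) of Theorem~\ref{th:spread}, each mark accounts for at most a $\beta$-fraction of the incidences of its point or flat. Any $B$-marking therefore marks at most $2B\beta I<I/2$ incidences. The second alternative of the proposition is impossible, so (\ref{eq:key}) holds. \qed

\paragraph{Arbitrary flats.}
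For $j=k,k-1,\dots,0$, we try to construct a set of at most $B^{k-j}$ flats of dimension $j$ inside each $h\in H$, and a set $G_j$ of at least $4^{j-k}I$ incidences. We require that, for each $(p,h)\in G_j$, the point $p$ lie on one of the $j$-flats of $h$. For $j=k$ we take $h$ itself and all the incidences.

Suppose that this has been done for some $j\ge1$. The chosen $j$-flats form a multiset of size at most $B^kn$, with multiplicities at most $s_j$. Regard each $(p,h)\in G_j$ as an incidence of $p$ with one of the $j$-flats of $h$. Apply Proposition~\ref{pr:key}, with $j$ in place of $k$ and with the same $c$. If (\ref{eq:key}) holds, then
$$
I\le4^k|G_j|=O^*\left((m^{j+1}n^{c+j}s_j)^{\frac1{c+j+1}}\right),
$$
and we are done.

Otherwise at least half of $G_j$ is marked. If a $j$-flat of $h$ shares a line with a marked flat of $p$, then so does $h$. As the points are spread, this accounts for at most $B\beta I\le|G_j|/4$ incidences. In the other marked incidences, of which there are at least $|G_j|/4$, the point lies on a marked $(j-1)$-flat. We take these incidences as $G_{j-1}$, and give $h$ the marked $(j-1)$-flats of all its $j$-flats.

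If the process reaches $j=0$, then $4^{-k}I\le|G_0|\le B^kn$. This proves part (b). \qed

\paragraph{Projections.}
In Corollary~\ref{cor:proj}, let $S\le m$ be the largest size of an image of $P$. Let $H$ consist of all the flats $p+\theta$ with $p\in P$ and $\theta\in\Theta$. There are at most $Sr$ of them, they have exactly $mr$ incidences with $P$, and all points are $(d,\beta)$-spread. Distinct flats of $H$ through a common $j$-flat have distinct directions, so there are at most $s_j$ of them. By part (b), up to a factor of $O((mr)^{2\eps})$, the number $mr$ is at most $Sr$, or at most $(m^{j+1}(Sr)^{c+j}s_j)^{1/(c+j+1)}$ for some $j\ge1$. Solving for $S$ and adjusting $\eps$ proves the corollary. \qed

\paragraph{Lower bounds.}
We use the higher-dimensional form of Elekes's grid~\cite{Elekes}. Write $[t]=\{1,\dots,t\}$. For integers $t,r\ge1$, let
$$
P=[t]^k\times[(k+1)rt]^c\subset\F^d\subseteq\F^D.
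$$
Let $H$ consist of the flats $x''=Xx'+b$, where $X\in[r]^{c\times k}$ and $b\in[rt]^c$. Each flat contains $t^k$ points, so
$$
|P|=(k+1)^ct^dr^c,\qquad|H|=t^cr^{c(k+1)},\qquad
I=t^dr^{c(k+1)}=\Theta\left(|P|^{\frac{k+1}{d+1}}|H|^{\frac d{d+1}}\right).
$$
Moreover,
$$
|P|^{k+1}/|H|=\Theta\big(t^{k(d+1)}\big),\qquad |H|^d/|P|^c=\Theta\big(r^{ck(d+1)}\big).
$$
For $m,n$ in the range of part (c), we can thus choose $t$ and $r$ so that $|P|\le m$ and $|H|\le n$, with equality up to constant factors. Both $t$ and $r$ are large when $A$ is large.

Repeatedly delete any point with fewer than $I/(4|P|)$ incidences, and any flat with fewer than $I/(4|H|)$, where these thresholds refer to the original configuration. At least $I/2$ incidences survive. Each remaining flat has at least $t^k/4$ points, and each remaining point lies on $\Omega(r^{ck})$ flats.

A $(k-1)$-flat contains at most $t^{k-1}$ of the grid points of a flat of $H$. So the remaining flats are $(4/t)$-spread. For the points, it suffices to test $c$-dimensional subspaces $\Pi$ of $\F^d$. The graph of $X$ meets $\Pi$ nontrivially if and only if a certain $c\times c$ determinant vanishes. This is a polynomial of degree at most $c$ in $X$, and it is nonzero because a generic $k$-dimensional subspace is a complement of $\Pi$. It therefore has at most $cr^{ck-1}$ zeros in $[r]^{c\times k}$. So the remaining points are $(d,O(1/r))$-spread. This proves the first assertion of part (c).

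For the term in (b) with index $j<k$, carry out this construction with $j$-flats in $\F^{c+j}\subset\F^D$. Extend each of these \emph{base} flats to a $k$-flat in $s$ different ways, each time adding $k-j$ direction vectors. Choose all the coordinates of all the added vectors to be algebraically independent over $\mathbb Q$.

Fix a point $p\in P$ and a $c$-flat $\Pi$ through it. If a base flat meets $\Pi$ exactly in $p$, then an extension of it can share a line with $\Pi$ only if its added vectors satisfy a nontrivial polynomial equation over the field generated by the $O(1)$ coordinates of $\Pi$. By comparing transcendence degrees, this happens for only $O(1)$ extensions in all. Hence the points remain $(d,O(1/r))$-spread. For the same reason, a $j$-flat lies in only $O(1)$ extensions of base flats other than itself, so we may take $s_j=s+O(1)$. With $m$ points and $n$ extended flats, the number of incidences is
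$$
\Omega\left(s\,\big(m^{j+1}(n/s)^{c+j}\big)^{\frac1{c+j+1}}\right)
=\Omega\left(\big(m^{j+1}n^{c+j}s_j\big)^{\frac1{c+j+1}}\right).
$$
This completes the proof of Theorem~\ref{th:spread}. \qed

\paragraph{Curved hypersurfaces.}
In the setting of Section~\ref{sec:main}, take $D=d$, $k=d-1$ and $c=1$. Then $y$ is a row vector of length $d$, and (R2) holds with $\psi=\nabla_y\Phi$. If the rotational curvature is nonzero, then $\nabla_x\Phi\ne0$, which is (R1). If $\xi\in E$ and $\lambda\psi+\partial_x\psi(\xi)=0$, then the row vector $(\lambda,\xi)$ annihilates the matrix that defines the rotational curvature. It must therefore be zero, which gives (R3).

A pair is marked at $x$ when $\nabla_x\Phi$ lies in the annihilator of a marked line. It is marked at $y$ when $\nabla_y\Phi$ lies in a marked proper subspace. By assumption, a $B$-marking marks at most $2B\beta|G|<|G|/2$ pairs of a nonempty $G$. Hence (\ref{eq:key}) holds with $s=1$, and this is Theorem~\ref{th:curved}. \qed

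\section{Discussion}\label{sec:disc}

{\bf (1)} The grids with unequal sides mentioned in the overview are themselves extremal. Let $t_1,\dots,t_k$ divide $S$, and take $P=[t_1]\times\dots\times[t_k]\times[(k+1)S]^c$. Take the flats $x''=Xx'+b$ in which $b\in[S]^c$ and the $a$th column of $X$ lies in $[S/t_a]^c$. With $t=t_1\cdots t_k$, we have $m=\Theta(tS^c)$, $n=S^{c(k+1)}/t^c$, and $I^{d+1}=(nt)^{d+1}=\Theta(m^{k+1}n^d)$. A sharp proof can therefore lose nothing on such configurations.

\medskip\noindent
{\bf (2)} Our bounds are sharp only up to the factor $(mn)^\eps$, and our value of $\beta$ is very small. We do not know whether the factor can be removed, or whether every $\beta<1$ is admissible. The proof also relies on the topology of $\R$. In view of~\cite{Lewko}, it is natural to ask for Theorem~\ref{th:main} in large positive characteristic.

\medskip\noindent
{\bf (3)} Our hypotheses are local, whereas those of~\cite{GK,SS4,Walsh} limit the number of lines in a variety. For $k\ge2$, a global version would also have to control the flats that meet a variety in excess dimension without lying in it. Finding the sharp form of such a statement remains open.

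\medskip\noindent
{\bf (4)} One may replace the points by $j$-flats, with $0<j<k$, and count containments in $\F^d$. Counting lattice subspaces suggests the bound $m^{(k+1)/(d+1)}n^{(d-j)/(d+1)}$ for nondegenerate configurations. For $k=d-1$ this problem is projectively dual to the one solved here. For $0<j<k<d-1$ our argument does not reach these exponents.

\end{document}
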